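\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,esint,geometry,hyperref}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\injrad}{injrad}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\minvol}{MinVol}
\DeclareMathOperator{\essminvol}{ess-MinVol}
\DeclareMathOperator{\e}{\mathbf{e}}
\newcommand{\cpb}{\overline{\mathbb{C}P}^2}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\begin{document}
\title[Complex surfaces and Einstein 4-manifolds]{Essential minimal volume of all complex surfaces and fundamental groups of Einstein 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Song proved that the essential minimal volume is comparable to the Euler characteristic $\e$ for Einstein $4$-manifolds and for complex surfaces of nonnegative Kodaira dimension. We strengthen both halves of this theorem. For every closed complex surface, the essential minimal volume is comparable to $|\e|$; this disproves a lower bound conjectured by Song. For Einstein manifolds we also control the collapsed part, which this invariant discards: the fundamental group of a closed non-flat Einstein $4$-manifold $M$ is generated by at most $C\e(M)$ elements, with $C$ universal.
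\end{abstract}

\section*{Introduction}

Gromov's minimal volume $\minvol(M)$ of a closed manifold is the infimum of the volumes of its metrics with $|\sec|\le1$ \cite{Gro}. Song \cite{Song} introduced a version which does not charge for collapsed regions:
$$\essminvol(M):=\lim_{\delta\to0}\ \inf\big\{\Vol(\{\injrad_g>\delta\},g);\ |\sec_g|\le1\big\}.$$
His main theorem gives a universal $C$ such that
\begin{equation}\label{song}
C^{-1}\e(M)\le\essminvol(M)\le C\e(M)
\end{equation}
when $M$ is a closed Einstein $4$-manifold or a closed complex surface of nonnegative Kodaira dimension.

Two questions remain. The first concerns surfaces of Kodaira dimension $-\infty$, whose Euler characteristic can have either sign. The second is how much topology the thin part of an Einstein manifold can hide. No bound on a minimal volume answers it: the manifolds $k(S^2\times S^2)\sharp(k+1)(S^1\times S^3)$ carry free circle actions \cite{Kot}, so their minimal volume is zero. Below, the \emph{rank} of a group is its least number of generators.

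\begin{theo}\label{main}
There is a universal constant $C$ with the following properties.
\begin{enumerate}
\item[(a)] Every closed complex surface $S$ satisfies
$$C^{-1}|\e(S)|\le\essminvol(S)\le C|\e(S)|.$$
\item[(b)] Every closed connected $4$-manifold $M$ with a non-flat Einstein metric satisfies
$$C^{-1}\e(M)\le\essminvol(M)+\rank\pi_1(M)\le C\e(M).$$
\end{enumerate}
\end{theo}

Part (a) is Theorem \ref{surfaces}, and part (b) combines \eqref{song} with Theorem \ref{rank}. For minimal class VII surfaces with $b_2>0$, and only for them and their blow-ups, (a) uses the global spherical shell conjecture, which is proved in the recent preprints \cite{OAI,VII}.

Let $\Sigma_\gamma$ be the closed oriented surface of genus $\gamma\ge2$. Song conjectured in \cite[Subsection 2.8]{Song} that $\essminvol((S^2\times\Sigma_\gamma)\sharp N)\ge c\gamma$ for all closed oriented $N$. Part (a) disproves this, since it gives
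$$\essminvol\big((S^2\times\Sigma_\gamma)\sharp(4\gamma-4)\cpb\big)=0.$$
The purpose of the conjecture was to obtain a new obstruction to Einstein metrics. That obstruction does hold, by part (b). Part (b) also applies to manifolds that the homology of finite covers cannot tell from $S^4$ (Corollary \ref{obstruction}).

Previously, Paternain and Petean \cite{PP} studied which complex surfaces carry $F$-structures, allowing orbits of dimension zero. Part (a) decides the case of positive rank. Our construction starts from a variant of Januszkiewicz's example \cite[Example 1.9]{CG86}. For the known obstructions to Einstein metrics see the survey \cite{LeB}. Part (b) is an Einstein analogue of the linear bounds by volume in nonpositive curvature \cite{BGS}, and especially of Gelander's bound on the rank of lattices \cite{Gel}.

The proof of (b) rests on the $\epsilon$-regularity theorem of Cheeger and Tian \cite{CT}, on Fukaya's description of collapsed limits \cite{F87,F88}, and on a theorem of Kapovitch and Wilking \cite{KW}. Subharmonicity of orbit volumes in Einstein manifolds has been used in \cite{NT,Lott,BL}. We combine it with a gradient estimate for a resolvent of the orbit volume, and show that outside $C\e(M)$ unit balls every path can be pushed towards less collapsed regions. Proposition \ref{drift} is modelled on the drift inequalities of Eskin and Margulis \cite{EM}. The use of a harmonic function in Proposition \ref{connect} is in the spirit of Li and Wang \cite{LW}.

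\section{Definitions and first properties}

The letters $C,c$ denote positive universal constants, and subscripts indicate further dependence. We write $f\asymp f'$ if $cf'\le f\le Cf'$. In this section all manifolds are complete, connected and $4$-dimensional, with $\Ric=-g$.

\subsection{Charts and limit spaces}\label{limits}
Set $v(x):=\Vol B(x,1)$. By Bishop--Gromov there is a universal $A_1>1$ such that $v(y)\le A_1v(x)$ whenever $d(x,y)\le1$.

Let $\Lambda$ be the universal constant of Subsection \ref{prelim}, and suppose that $|\Rm|\le\Lambda$ on $B(x,10)$. For a small universal $\rho$, pull the metric back by $\pi=\exp_x$ to the ball $\tilde B_{10\rho}\subset T_xM$. We call this the \emph{chart} at $x$; its metric is universally bounded in each $C^m$. A \emph{deck transformation} is a local isometry $\alpha:\tilde B_{3\rho}\to\tilde B_{10\rho}$ with $\pi\circ\alpha=\pi$. By the volume count of \cite[Section 4]{CGT}, their number is $\asymp1/v(x)$, and
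\begin{equation}\label{count}
\injrad(x)\ge cv(x),\qquad c\fint_{\tilde B_\rho}|f\circ\pi|\le\fint_{B(x,\rho)}|f|\le C\fint_{\tilde B_{2\rho}}|f\circ\pi|.
\end{equation}

A \emph{limit space} $(X,x,\mu)$ is a pointed measured Gromov--Hausdorff limit of spaces $(M_i,x_i,\Vol/v(x_i))$, where $v(x_i)\to0$ and $|\Rm|\le\Lambda$ on $B(x_i,R_i)$ with $R_i\to\infty$. On $X$ we put $v(x)=\mu(B(x,1))$. The class of limit spaces is compact and, up to scaling $\mu$, closed under change of base point. We use the following facts from \cite{F87,F88,CFG}; see also \cite[Section 2]{SZ}.
\begin{itemize}
\item $X$ is an Alexandrov space of curvature $\ge-C$ and dimension $4-k$, with $k\ge1$. We call $k$ the \emph{rank} of $X$.
\item Charts subconverge smoothly to charts $\pi:\tilde B_{10\rho}\to X$. Deck transformations converge to a local Lie group of isometries, and $X$ is locally the quotient by this group. Its Lie algebra $\mathfrak g$ is nilpotent of dimension $k$, and generic orbits have dimension $k$.
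\item $\mu=W\mathcal H^{4-k}$, where $W\circ\pi=|\xi_1\wedge\dots\wedge\xi_k|$ for a suitable basis of $\mathfrak g$. The Laplacian of $(X,\mu)$ is that of the charts, acting on invariant functions. The inequalities on averages in \eqref{count} persist.
\end{itemize}
Put $a(x):=\mathcal H^{4-k}(B(x,1))\le C$. If limit spaces of rank $k$ converge and $a\to0$ at the base points, then the limit has rank $>k$ \cite[Theorem 10.8]{BGP}.

Let $P_t$ be the heat semigroup of a manifold or of a limit space. Its kernel satisfies the Gaussian bounds of Li and Yau \cite{LY}, and converges under measured Gromov--Hausdorff convergence \cite{AHT}. Hence $v^sP_t(v^{-s})$, evaluated at the base point, is continuous under such convergence. It is at most $C_T$ when $t\le T$ and $0<s<1$. Stochastic completeness gives the maximum principle:
\begin{itemize}
\item[(MP)] if $u$ is continuous and bounded above, and $\Delta u\ge\epsilon u$ weakly on $\{u>0\}$ for some $\epsilon>0$, then $u\le0$.
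\end{itemize}

\subsection{First properties}

\begin{lemme}\label{resolvent}
On a manifold or a limit space, suppose that $\fint_{B(x,1)}|f|^8\le K^8$ for all $x$. Then $(2-\Delta)u=f$ has a solution with $|u|\le CK$.
\end{lemme}
\begin{proof}
The Gaussian bounds give $|P_tf|\le(P_t|f|^8)^{1/8}\le CK(1+t^{-1/4})$. Take $u=\int_0^\infty e^{-2t}P_tf\,dt$.
\end{proof}

\begin{lemme}\label{killing}
Let $\xi_1,\dots,\xi_k$ be commuting, pointwise independent Killing fields. Let $\Pi$ be the orthogonal projection onto their span, and $h=\log|\xi_1\wedge\dots\wedge\xi_k|$. Then $\Delta h=k+\tau$ with $\tau\ge0$, and $\langle\Pi,\nabla^2u\rangle=\langle\nabla u,\nabla h\rangle$ for every invariant function $u$. If $k=1$, then $\tau>0$ wherever $d\xi_1^\flat$ does not vanish on $\xi_1^\perp$.
\end{lemme}
\begin{proof}
We may assume the $\xi_i$ orthonormal at the point considered. The vector $\nabla_{\xi_i}\xi_j=-\frac12\nabla\langle\xi_i,\xi_j\rangle$ is orthogonal to the span. Thus $\nabla h=-\sum\nabla_{\xi_i}\xi_i$, which gives the formula for $u$. Since $\Delta\xi_i=\xi_i$,
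$$\Delta h=k+\sum_i|\nabla\xi_i|^2-2\sum_{i,j}|\nabla_{\xi_j}\xi_i|^2=k+\sum_i|(1-\Pi)\nabla\xi_i(1-\Pi)|^2.\qedhere$$
\end{proof}

\begin{lemme}\label{bochner}
Let $\phi,\psi$ be smooth with $\Delta\phi=k+2(\phi-\psi)$. For any orthogonal projection $\Pi$ of rank $k$,
$$(2-\Delta)(k-|\nabla\phi|^2)=2|\nabla^2\phi-\Pi|^2+4\big(\langle\Pi,\nabla^2\phi\rangle-\langle\nabla\phi,\nabla\psi\rangle\big).$$
\end{lemme}
\begin{proof}
By Bochner's formula, both sides equal $2k+2|\nabla^2\phi|^2-4\langle\nabla\phi,\nabla\psi\rangle$.
\end{proof}

\subsection{A potential on limit spaces}

\begin{prop}\label{potential}
Every limit space $X$ has rank $k\le3$, and carries a locally Lipschitz function $\phi$ with
$$e^\phi\asymp v/a,\qquad\Delta\phi\ge\max\{|\nabla\phi|^2,c\}\quad\text{weakly.}$$
If $k\le2$, then $W\le e^\phi$. If $k=3$, then $X$ is a line or a half-line on which $v$ is monotone, and for a universal $D_0$,
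\begin{equation}\label{line}
|\log v(z)-\log v(z')|\le1\ \Longrightarrow\ d(z,z')\le D_0.
\end{equation}
\end{prop}
\begin{proof}
If $k=4$, a nonzero central element of $\mathfrak g$ would have constant length, contradicting Lemma \ref{killing}.

\emph{The case $k\le2$.} Here $\mathfrak g$ is abelian. Let $h=\log W$. Let $e^{2h_0}$ be the Gram determinant of the same basis $(\xi_i)$ for the inner product $\langle\xi,\xi'\rangle+\langle\nabla\xi,\nabla\xi'\rangle$. Then $h_0$ is a function on $X$ and $h\le h_0$. By the Killing transport equations, the derivatives of $h_0$ are universally bounded in charts.

Charts, together with bases that are orthonormal for this inner product at the centre, form a precompact family. In any limit the wedge product of the basis is not identically zero on $\tilde B_{\rho/2}$, since two Killing fields which are everywhere parallel are linearly dependent. So $W\ge ce^{h_0}$ on some ball of radius $c$ in $B(x,1)$. By the doubling property of $\mathcal H^{4-k}$ we get $v\asymp e^{h_0}a$. It follows that $\fint_{B(x,1)}e^{h_0-h}\,d\mu\le C$, so $h-h_0$ has bounded $L^8$ averages.

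Use Lemma \ref{resolvent} to solve $(2-\Delta)u=\Delta h_0-k+2(h-h_0)$, and set $\phi=h_0+u$. Then
$$|\phi-h_0|\le C,\qquad\Delta\phi=k+2(\phi-h).$$
By $W^{2,8}$ estimates in charts, $\nabla\phi$ is continuous and bounded. Lemma \ref{killing} gives $\Delta(h-\phi)\ge2(h-\phi)$ where $W>0$. So $h\le\phi$ by (MP), and $\Delta\phi\ge k$.

Lemmas \ref{killing} and \ref{bochner} give $(2-\Delta)(k-|\nabla\phi|^2)\ge0$ where $W>0$. Since $h$ is subharmonic, the closed set $\{W=0\}$ is polar, and the inequality holds weakly everywhere. By (MP), $|\nabla\phi|^2\le k$.

\emph{The case $k=3$.} Now $X$ is a $1$-manifold, possibly with boundary, with arclength $t$. Over interior points the orbits are hypersurfaces. Let $S$ be their shape operator and $H=\operatorname{tr}S=W'/W$. The Riccati equation $H'=1-|S|^2$ shows that $|H|\le C$ at distance $\ge\frac12$ from $\partial X$. We claim that $X$ is $\mathbb R$ or $[0,\infty)$, that $H>0$ for a suitable orientation, and that $H\ge c$ at distance $\ge1$ from $\partial X$.

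If $\mathfrak g$ is abelian, the orbits are flat and the Gauss equation reads $H^2=|S|^2+2$. So $W$ is strictly monotone. At an endpoint with $W>0$, the isotropy group would reverse the normal and force $H=0$. Hence $W$ vanishes at endpoints, and the claim follows.

Otherwise $\mathfrak g$ is the Heisenberg algebra. Let $V$ be the length of a nonzero central field $\xi$, and put $\kappa=V'/V$ and $\theta=H-\kappa$. The form $\xi^\flat$ is a contact form on the orbits, so Lemma \ref{killing} gives $\kappa'+H\kappa>1$. Since $|S|^2\ge\kappa^2+\theta^2/2$, we obtain
$$(W\kappa)'>0,\qquad(\theta/V)'<-\tfrac12V(\theta/V)^2.$$
The first inequality excludes a circle. At an endpoint, either $V=0$ or $\kappa\to0$. In both cases $\kappa>0$ in the interior, for the orientation pointing away from that endpoint. So there is at most one endpoint.

If $\kappa(t_0)\ge0$, then $V$ increases on $[t_0,\infty)$. This forces $\theta>0$ everywhere, since otherwise $\theta/V$ would reach $-\infty$ in finite time. On a line we can apply this to both orientations, so $\kappa$ never vanishes. Thus in all cases we may assume $\kappa>0$ and $\theta>0$. Finally $\kappa'\ge1-C\kappa$ at distance $\ge\frac12$ from $\partial X$, so $H>\kappa\ge c$ at distance $\ge1$. This proves the claim.

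The claim shows that $v$ is increasing and that $v\asymp W$ at distance $\ge1$ from $\partial X$, which gives \eqref{line}. In that region set $\phi=-\log\int_t^\infty W^{-1}$. Then $e^\phi\asymp W$ and $\Delta\phi=(\phi')^2\ge c$. On a half-line, extend $\phi$ to $[0,1]$ by $\phi(1)+c'(t^2-1)$. For a small universal $c'$ the corner at $t=1$ is convex, and $\Delta\phi\ge2c'\ge(\phi')^2$ on $(0,1)$. Since $1\le a\le2$, we are done.
\end{proof}

\begin{prop}\label{drift}
For $0<s<1$, every limit space satisfies $P_t(v^{-s})\le C_se^{-c_st}v^{-s}$.
\end{prop}
\begin{proof}
Constants here depend on $s$. Proposition \ref{potential} gives $\Delta e^{-s\phi}\le-ce^{-s\phi}$, hence
$$P_te^{-s\phi}\le e^{-ct}e^{-s\phi}.$$
This settles rank $3$, and we continue by descending induction on the rank $k$. Choose $T$ such that $P_Tv^{-s}\le\frac14v^{-s}$ in ranks $>k$. By compactness there is $a_0>0$ such that, in rank $k$, we have $P_Tv^{-s}\le\frac12v^{-s}$ wherever $a\le a_0$. Where $a>a_0$ we have $P_Tv^{-s}\le Cv^{-s}\le Ce^{-s\phi}$. So everywhere
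$$P_Tv^{-s}\le\tfrac12v^{-s}+Ce^{-s\phi}.$$
Iterate this inequality, and use $e^{-s\phi}\le Cv^{-s}$.
\end{proof}

\subsection{Connecting the less collapsed regions}
We call a limit space of rank $1$ a \emph{cusp} if $W>0$ and it carries a function $\phi$ with $\nabla^2\phi=\Pi$ and $|\nabla\phi|=1$ in charts. Here $\Pi$ is the projection onto the orbits. An example is the limit along the end of the product of a closed hyperbolic surface with a hyperbolic cusp.

\begin{prop}\label{connect}
There is a universal $A_0\ge1$ with the following property. If a limit space is a cusp or has rank $\ge2$, then any two of its points $y,y'$ are joined by a path along which $v\ge A_0^{-1}\min\{v(y),v(y')\}$.
\end{prop}
\begin{proof}
In rank $3$ this is the monotonicity of $v$. On a cusp, the Lie derivative of $g$ along $\nabla\phi$ is $2\Pi$. So the flow of $\nabla\phi$ acts on $X$ by isometries, and at time $t$ it multiplies $W$ and $v$ by $e^t$. Take any path from $y$ to $y'$, flow it for a long time, and join its ends to $y$ and $y'$ by flow lines.

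Now let $k=2$, and let $\phi$ be given by Proposition \ref{potential}.

\emph{Step 1: the sets $\{\phi>b\}$ are connected.} Suppose not. Let $U_1$ be a component and $U_2$ the union of the others. By (MP), $\phi$ is unbounded on each component. Since $\Delta e^{-\phi}\le0$, the functions $u_j=(1-e^{b-\phi})\mathbf 1_{U_j}$ are subharmonic. Hence $P_tu_1$ increases to a harmonic function $u$ with $u_1\le u\le1-u_2$. This function is not constant. The gradient estimate for positive harmonic functions in charts gives
$$|\nabla u|\le C\min\{u,1-u\}\le C\min\{1,e^{b-\phi}\}.$$
As $W\le e^\phi$, the function $G=|\nabla u|W^{2/3}$ is bounded.

Where $G>0$, put $h=\log W$, $q=\log|\nabla u|$ and $\nu=\nabla u/|\nabla u|$. Let $S$ be the restriction of $\nabla^2u/|\nabla u|$ to $\nu^\perp$. Bochner's formula reads $\Delta q=|S|^2-(\partial_\nu q)^2-1$. By Lemma \ref{killing}, the trace of $S$ on the tangent plane of the orbit is $\partial_\nu h$, so $|S|^2\ge\frac12(\partial_\nu h)^2$. Also
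$$(\partial_\nu q)^2=\big(\partial_\nu\log G-\tfrac23\partial_\nu h\big)^2\le\tfrac12(\partial_\nu h)^2+9|\nabla\log G|^2.$$
Since $\Delta h\ge2$, we get $\Delta\log G\ge\frac13-9|\nabla\log G|^2$, that is, $\Delta G^9\ge3G^9$. By (MP), $G=0$. So $u$ is constant, a contradiction.

\emph{Step 2: from $\phi$ to $v$.} Scale $\mu$ so that $\min\{v(y),v(y')\}=1$. By Step 1 there is a path from $y$ to $y'$ on which $\phi\ge-C$, and therefore $a\le Cv$. By compactness and \eqref{line}, there is a universal $\epsilon\in(0,1)$ such that, for each point $z$ of the path with $v(z)\le\epsilon$,
\begin{equation}\label{gap}
d(z,z')=D_0+1\ \Longrightarrow\ |\log v(z)-\log v(z')|>1.
\end{equation}

Consider the finitely many maximal subarcs in $\{v<\epsilon\}$ which reach $\{v\le\epsilon/2\}$. Split such an arc at a minimum of $v$. Approximate $\log v$ on it, within $\frac12$, by a piecewise linear interpolant with a node at that minimum. By the mountain climbing lemma \cite{Whi}, two points can move continuously from the minimum to the two ends of the arc, while the interpolant takes the same value at both. By \eqref{gap} their distance never reaches $D_0+1$. So the arc can be replaced by a geodesic of length at most $D_0+1$, on which $v\ge c\epsilon$.
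\end{proof}

\section{Fundamental groups of Einstein $4$-manifolds}

\subsection{Preliminaries}\label{prelim}
A closed Einstein $4$-manifold satisfies $\int_M|\Rm|^2=8\pi^2\e(M)$. In particular $\e(M)\ge1$ unless it is flat. We need two further results.

By Cheeger and Tian \cite[Theorem 0.8]{CT}, there are universal $\epsilon_0$ and $\Lambda$ such that, if $\Ric=-g$ and $\int_{B(x,1)}|\Rm|^2\le\epsilon_0$, then $|\Rm|\le\Lambda$ on $B(x,\frac12)$.

By Kapovitch and Wilking \cite[Theorem 2.5]{KW}, in a complete $4$-manifold with $\Ric\ge-3g$, the subgroup of $\pi_1(M,x)$ generated by the loops of length $\le r$ has rank at most $C_r$. (Their theorem is applied to the cover associated with this subgroup.)

\subsection{The linear bound}

\begin{theo}\label{rank}
Every closed connected non-flat Einstein $4$-manifold satisfies
$$\rank\pi_1(M)\le C\e(M).$$
\end{theo}

If $\Ric\ge0$, scale the diameter to $1$; then $\rank\pi_1(M)\le C$ by \cite{KW}. So from now on $M$ is closed and $\Ric=-g$.

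\subsection{Thick-thin decomposition}
Call $x\in M$ \emph{$R$-deep} if $\int_{B(x,R)}|\Rm|^2<1/R$. Since $|\Rm|\ge c$ pointwise, manifolds pointed at $R_i$-deep points, with $R_i\to\infty$, subconverge to a limit space. Fix a maximal $1$-separated set $\mathcal N\subset M$. The balls of radius $R$ centred on $\mathcal N$ have overlap at most $C_R$, so
\begin{equation}\label{shallow}
\#\{x\in\mathcal N;\ x\text{ is not $R$-deep}\}\le C_R\e(M).
\end{equation}

\begin{lemme}\label{sum}
For $0<\delta<1$ we have $\sum_{x\in\mathcal N}v(x)^\delta\le C_\delta\e(M)$.
\end{lemme}
\begin{proof}
Let $s=1-\delta$. By Proposition \ref{drift} and compactness there are $T,R$, depending only on $\delta$, such that $P_Tv^{-s}\le\frac12v^{-s}$ at $R$-deep points. Let $K$ be the set of the other points. Then
$$\int_Mv^{-s}=\int_MP_Tv^{-s}\le\frac12\int_Mv^{-s}+C_\delta\int_Kv^{-s}.$$
By \eqref{shallow}, $K$ is covered by $C_\delta\e(M)$ unit balls, and the integral of $v^{-s}$ over each is at most $C$. Finally $\int_Mv^{-s}\asymp\sum_{\mathcal N}v^\delta$.
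\end{proof}

\subsection{Shortest loops}
Let $R_0$ be a large universal constant, and work in the chart at an $R_0$-deep point $x$. Give the orthonormal frame bundle its canonical metric. For a deck transformation $\alpha$ and a frame $f$ at $z$, put $\|\alpha\|_z=d(f,\alpha f)$. This does not depend on $f$, and it is symmetric and subadditive in $\alpha$. We omit $z$ when it is the centre. Set
$$\ell(\pi z):=\min_{\alpha\ne1}\|\alpha\|_z.$$
This is the length of a shortest geodesic loop in the frame bundle of $M$, so it is independent of the chart. The frame bundle has dimension $10$. So \eqref{count} and the count of deck transformations give
\begin{equation}\label{ell}
cv\le\ell\le Cv^{1/10}.
\end{equation}
In particular $\ell$ is small when $R_0$ is large.

Deck transformations preserve the canonical parallelism of the frame bundle. By Gronwall's lemma, $\log\|\alpha\|_z$ is $C$-Lipschitz in $z$, and $|\alpha-\mathrm{id}|_{C^m}\le C_m\|\alpha\|$. Thus $\log\ell$ is locally $C$-Lipschitz. When $\|\alpha\|,\|\beta\|\le c$, put $\xi_\alpha(z)=\exp_z^{-1}(\alpha z)$, and put $\Xi_\alpha=\exp_f^{-1}(\alpha f)$ for a fixed frame $f$. Taylor expansion, applied in particular to $\alpha^*g=g$, gives
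\begin{gather}
|\xi_\alpha|_{C^4}\le C\|\alpha\|,\qquad|\xi_\alpha|+|\nabla\xi_\alpha|\ge c\|\alpha\|,\qquad|\mathcal L_{\xi_\alpha}g|_{C^1}\le C\|\alpha\|^2,\label{almost}\\
\Xi_{\alpha\beta}=\Xi_\alpha+\Xi_\beta+O(\|\alpha\|\,\|\beta\|).\label{linear}
\end{gather}

Let $\Omega$ be the open set of $R_0$-deep points where $v>\ell^{5/4}$.

\begin{lemme}\label{loops}
\begin{enumerate}
\item[(i)] In the chart at a point of $\Omega$, a single pair $\alpha^{\pm1}$ realizes $\ell$ at all points of $\tilde B_{2\rho}$, and no other element realizes it.
\item[(ii)] If $x_i\in M_i$ is $R_i$-deep, $R_i\to\infty$, and $(M_i,x_i)$ converges to a limit space of rank $1$, then $\liminf v(x_i)/\ell(x_i)>0$.
\end{enumerate}
\end{lemme}
\begin{proof}
Let $\alpha$ realize $\ell$ at some point. Suppose that $\beta\ne1$ has small norm and that $\|\beta\alpha^{\pm1}\|\ge\|\beta\|$ there. Squaring and using \eqref{linear}, we get
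$$2|\langle\Xi_\alpha,\Xi_\beta\rangle|\le\ell^2+C\ell\|\beta\|^2.$$
So the lines spanned by $\Xi_\alpha$ and $\Xi_\beta$ make an angle of at least $\pi/4$. Also $\Xi_{\alpha^m}=m\Xi_\alpha+O(m^2\ell^2)$ for $|m|\le c/\ell$.

(i) If $\beta\ne\alpha^{\pm1}$ also realizes $\ell$, the angle bound applies. Hence $\alpha^m=\beta^n$ with $|m|,|n|\le c/\ell$ forces $m=n=0$. The products $\alpha^m\beta^n$ then provide $c\ell^{-2}$ distinct deck transformations, so $v\le C\ell^2$. This is impossible for large $R_0$, because $v\ge c\ell^{5/4}$ throughout the chart. So the minimizing pair is unique at each point, and by continuity it is constant.

(ii) Suppose that $v/\ell\to0$ along a subsequence. Let $\beta_i$ be a shortest element which is not of the form $\alpha_i^m$ with $|m|\le c/\ell$. For each $\epsilon>0$, at least $c_\epsilon/v$ elements have norm below $\epsilon$, by the pigeonhole principle. So $\|\beta_i\|\to0$. The elements $\beta_i\alpha_i^{\pm1}$ are not of that form either: otherwise $|m|\ell\to0$, and $\beta_i=\alpha_i^{m\mp1}$ would be. Thus the angle bound applies. The powers of $\alpha_i$ and of $\beta_i$ then subconverge to two local one-parameter groups with independent generators, and the rank is at least $2$.
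\end{proof}

\subsection{An integral estimate}
With $\alpha$ as in Lemma \ref{loops}(i), $\psi:=\log|\xi_\alpha|$ is a well-defined smooth function on $\Omega$. It plays the role of $\log W$. The function $\log\ell$ is smooth on $\Omega$ as well, with universally bounded derivatives. By \eqref{count},
\begin{equation}\label{length}
c\ell^{5/4}\le cv\le|\xi_\alpha|\le\ell.
\end{equation}

By \eqref{almost}, the set $\{|\xi_\alpha|<t\ell\}$ has volume at most $Ct$ in the chart. So $\psi-\log\ell$ has bounded $L^8$ averages. Use Lemma \ref{resolvent} to solve
$$(2-\Delta)u=\big(\Delta\log\ell-1+2(\psi-\log\ell)\big)\mathbf 1_\Omega$$
on $M$. On $\Omega$, set
$$\phi:=\log\ell+u,\qquad F:=\Delta\phi-|\nabla\phi|^2.$$
Then $\Delta\phi=1+2(\phi-\psi)$ and $e^\phi\asymp\ell$. Let $d_\Omega$ be the distance to $M\setminus\Omega$, and let $\Pi$ be the projection onto $\xi_\alpha$ in a chart.

\begin{lemme}\label{super}
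On $\{d_\Omega\ge1\}$ we have $|\nabla\phi|\le C$, $F\ge-C$, and
$$(2-\Delta)F\ge2|\nabla^2\phi-\Pi|^2-C\ell^{1/2}.$$
\end{lemme}
\begin{proof}
The gradient bound follows from $W^{2,8}$ estimates in charts. Since
$$F=2(\phi-\psi)+(1-|\nabla\phi|^2)$$
and $\psi\le\log\ell$, we get $F\ge-C$.

By \eqref{almost}, $\xi=\xi_\alpha/\ell(x)$ is a Killing field up to an error $O(\ell)$ in $C^1$. So $\Delta\xi=\xi+O(\ell)$ and $|\nabla\xi|^2\ge2|\nabla|\xi||^2-C\ell$. Since $|\xi|\ge c\ell^{1/4}$ by \eqref{length}, this gives
$$(2-\Delta)(\phi-\psi)=\Delta\psi-1\ge-C\ell|\xi|^{-2}\ge-C\ell^{1/2}.$$

We also have $|\psi-\log\ell(x)|_{C^2}\le C\ell^{-1/2}$, so $|\nabla^3\phi|\le C\ell^{-1/2}$ by Schauder estimates. Let $\sigma$ be the unit speed geodesic from $z$ to $\alpha z$, and $L=|\xi_\alpha(z)|$ its length. The lift of $\phi$ is $\alpha$-invariant, so the first variation formula gives
$$\langle\nabla\phi,\nabla\psi\rangle(z)=\frac{(\phi\circ\sigma)'(L)-(\phi\circ\sigma)'(0)}{L}=\langle\Pi,\nabla^2\phi\rangle(z)+O(\ell^{1/2}).$$
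Now apply Lemma \ref{bochner} with $k=1$.
\end{proof}

For large $R_0$ we have $(2-\Delta)F\ge-1$ on $\{d_\Omega\ge1\}$. On a ball $B(x,D-1)$ in this set, compare $F$ with
$$-\frac12-C\,\frac{\cosh(c\,d(x,\cdot))}{\cosh(c(D-1))}.$$
This shows that $F\ge-1$ on $\{d_\Omega\ge D\}$, for a universal $D\ge2$. Choose a smooth cut-off function $\chi$ with $|\nabla\chi|+|\Delta\chi|\le C$, equal to $0$ on $\{d_\Omega\le D\}$ and to $1$ on $\{d_\Omega\ge D+2\}$.

\begin{prop}\label{integral}
We have $\int_M\chi|F|e^{-\phi}\le C\e(M)$.
\end{prop}
\begin{proof}
Let $T=\{D\le d_\Omega\le D+2\}$. If $x\in\mathcal N$ and $B(x,1)$ meets the support of $\chi$, then
$$\int_{B(x,1)}e^{-\phi}\le Cv(x)/\ell(x)\le C.$$
Suppose that $B(x,1)$ meets $T$ and that $x$ is $(R_0+D+4)$-deep. Then $v\le\ell^{5/4}$ somewhere in $B(x,D+4)$, so $v(x)/\ell(x)\le Cv(x)^{1/40}$ by \eqref{ell}. Hence \eqref{shallow} and Lemma \ref{sum} give
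$$\int_Te^{-\phi}\le C\e(M),\qquad\int_M\chi\ell^{1/2}e^{-\phi}\le C\sum_{\mathcal N}v^{1/20}\le C\e(M).$$

The key identity is $\Delta e^{-\phi}=-Fe^{-\phi}$. First, it gives
$$\int_M\chi Fe^{-\phi}=\int_M\langle\nabla\chi,\nabla e^{-\phi}\rangle\le C\e(M).$$
Next, $F_-=\max\{-F,0\}$ satisfies $(2-\Delta)F_-\le C\ell^{1/2}$ weakly. Testing against $\chi e^{-\phi}$ gives
$$\int_M\chi(2+F)F_-e^{-\phi}\le C\int_M\chi\ell^{1/2}e^{-\phi}+C\int_Te^{-\phi}\le C\e(M).$$
Since $2+F\ge1$ on the support of $\chi$ and $|F|=F+2F_-$, the proposition follows.
\end{proof}

\subsection{End of the proof}
Put $A=4A_0A_1^2$. The heat kernel $P_T(x,\cdot)$ has at least half of its mass in a ball of radius $C_T$. So Proposition \ref{drift} and compactness provide universal $r\ge3$ and $R_1$ such that
\begin{equation}\label{up}
\text{each $R_1$-deep $x$ is within distance $r$ of some $y\in\mathcal N$ with $v(y)\ge Av(x)$.}
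\end{equation}

\begin{lemme}\label{push}
There are universal $R\ge R_1$ and $\eta>0$ with the following property. Let $x$ be $R$-deep, with $\int_{B(x,1)}\chi|F|e^{-\phi}\le\eta$. Let $\sigma$ be a path of length $\le3r$ passing through $x$, whose endpoints lie in $\{v\ge Av(x)\}$. Then $\sigma$ is homotopic, with fixed endpoints, to a path in $\{v>A_1v(x)\}$.
\end{lemme}
\begin{proof}
Otherwise there are counterexamples $(M_i,x_i,\sigma_i)$ with $R_i\to\infty$ and $\eta_i\to0$. We may assume that $(M_i,x_i)$ converges to a limit space $X$.

We first show that if $X$ has rank $1$, then it is a cusp. By Lemma \ref{loops}(ii), on a ball of any fixed radius around $x_i$ we eventually have $\chi=1$ and a positive lower bound for $v/\ell$. By \eqref{length}, $\xi_{\alpha_i}/\ell(x_i)$ subconverges in charts to a nowhere vanishing generator of $\mathfrak g$. The functions $\phi_i-\log\ell(x_i)$ subconverge, smoothly in charts, to a function $\phi$ on $X$. By Lemma \ref{super}, $F=\Delta\phi-|\nabla\phi|^2$ satisfies
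$$F\ge-1,\qquad(2-\Delta)F\ge2|\nabla^2\phi-\Pi|^2.$$
So $F\ge0$ by (MP). Since $\eta_i\to0$, $F$ vanishes on a unit ball, hence everywhere by the strong maximum principle. Therefore $\nabla^2\phi=\Pi$ and $|\nabla\phi|^2=\Delta\phi=1$.

Let $y_i,y_i'$ be the endpoints of $\sigma_i$, and $U_i$ the component of $\{v>A_1v(x_i)\}$ containing $y_i$. Let $(\hat M_i,\hat y_i)$ be the cover associated with the image of $\pi_1(U_i,y_i)$ in $\pi_1(M_i,y_i)$. Write $\hat v$ for the volume of its unit balls, so that $\hat v\ge v$. The component $\hat U_i\ni\hat y_i$ of the preimage of $U_i$ projects homeomorphically onto $U_i$. If $v(z)>A_1^2v(x_i)$ and $z\in U_i$, then $B(z,1)\subset U_i$. Hence
\begin{equation}\label{same}
\hat v=v\quad\text{at the points of $\hat U_i$ where }v>A_1^2v(x_i).
\end{equation}

In particular $(\hat M_i,\hat y_i)$ subconverges to a limit space $\hat X$. The balls of radius $\frac12$ at $\hat y_i$ and $y_i$ are isometric, so $\hat X$ and $X$ have the same rank. The charts of $\hat M_i$ are charts of $M_i$ with fewer deck transformations, so the Lie algebras agree. Pulling back the $\phi_i$, we see that $\hat X$ is a cusp if $X$ is. Thus Proposition \ref{connect} applies to $\hat X$.

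Lift $\sigma_i$ to a path from $\hat y_i$ to a point $\hat y_i'$. For large $i$, these two points are joined by a path on which $\hat v\ge Av(x_i)/2A_0=2A_1^2v(x_i)$. By \eqref{same} and continuity, this path never leaves $\hat U_i$. Its projection is a path in $U_i$ which differs from $\sigma_i$ by an element of the image of $\pi_1(U_i,y_i)$. So $\sigma_i$ is homotopic to a path in $U_i$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rank}]
Call $x\in\mathcal N$ \emph{good} if it is $(R+r)$-deep and $\int_{B(x,1)}\chi|F|e^{-\phi}\le\eta$, and \emph{bad} otherwise. By \eqref{shallow} and Proposition \ref{integral}, at most $C\e(M)$ points are bad.

We define a graph $\Gamma$ with vertex set $\mathcal N$, whose edges are paths in $M$. At a good point $x$ we attach one edge: a path of length $\le r$ to a point given by \eqref{up}. At a bad point $x$ we attach a shortest path to each point of $\mathcal N$ within distance $r$. We also attach at most $C$ loops generating the same subgroup as the loops of length $\le2r$ at $x$. In total $\Gamma$ has at most $\#\mathcal N+C\e(M)$ edges.

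Order $\mathcal N=\{x_1,x_2,\dots\}$ so that $v(x_j)$ is nonincreasing. We show by induction on $j$ that every path $\sigma$ of length $\le r$ from $x_j$ to a point $x_i$, $i\le j$, is homotopic to an edge path of $\Gamma$. This is clear if $x_j$ is bad.

Let $x_j$ be good, and let $\sigma_j$ be its edge. The point $x_i$ is $R$-deep, so \eqref{up} gives a path $\sigma'$ of length $\le r$ from $x_i$ to a point of $\mathcal N$ where $v\ge Av(x_i)\ge Av(x_j)$. If $i=j$, take $\sigma'=\sigma_j$. If $i<j$, then $\sigma'$ is homotopic to an edge path by induction.

By Lemma \ref{push}, $\sigma_j^{-1}\sigma\sigma'$ is homotopic to a path in $\{v>A_1v(x_j)\}$. Each point of that path is within distance $1$ of a point of $\mathcal N$ where $v>v(x_j)$. So the path is homotopic to a concatenation of paths of length $\le3$ between points of index $<j$. By induction it is homotopic to an edge path, and then so is $\sigma$.

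Every path between points of $\mathcal N$ is homotopic to a concatenation of paths of length $\le3$ between such points. Hence $\Gamma$ is connected and $\pi_1(\Gamma)\to\pi_1(M)$ is onto. The free group $\pi_1(\Gamma)$ has rank at most $C\e(M)+1$.
\end{proof}

\subsection{Obstructions and further remarks}

\begin{coro}\label{obstruction}
\begin{enumerate}
\item[(i)] There is $c>0$ such that a closed $4$-manifold $M$ homotopy equivalent to some $(S^2\times\Sigma_\gamma)\sharp N$ has no Einstein metric if $\e(M)<c\gamma$.
\item[(ii)] There are integral homology $4$-spheres without nontrivial finite covers, such that no closed manifold homotopy equivalent to them has an Einstein metric.
\end{enumerate}
\end{coro}
\begin{proof}
In (i), $\rank\pi_1(M)\ge2\gamma$, and $M$ is not flat because $\pi_2(M)\ne0$.

For (ii), Higman's group \cite{Hig} is infinite, has a balanced presentation, and has no nontrivial finite quotient. The boundary of a $5$-dimensional thickening of its presentation complex is a homology sphere with this group. The connected sum of $k$ copies has $\e=2$ and no nontrivial finite cover. Its fundamental group has rank at least $k$, by Grushko's theorem. Take $k$ large.
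\end{proof}

The linear order in Theorem \ref{rank} is optimal, as the products $\Sigma_2\times\Sigma_\gamma$ show. One may hope that $M$ even has a handle decomposition with $C\e(M)$ handles. We do not prove this; our argument uses the regions where curvature concentrates only through their fundamental groups. Nor do we address here Song's conjecture that \eqref{song} holds for $\minvol$.

\section{Essential minimal volume of complex surfaces}

\subsection{Preliminaries}
Besides \eqref{song}, we use two results of Song. For closed $4$-manifolds,
\begin{gather}
|\e(M)|\le C\essminvol(M),\label{lower}\\
\essminvol(M\sharp k\cpb)\le C(\essminvol(M)+k)\qquad(k\ge1).\label{blow}
\end{gather}
The first is \cite[Lemma 2]{Song}. It is stated there without the absolute value, but its proof by the Chern--Gauss--Bonnet formula bounds $|\e|$. The second is a case of \cite[Lemma 3]{Song}.

A surface of Kodaira dimension $-\infty$ is obtained by blowing up $\mathbb CP^2$, a geometrically ruled surface, or a minimal surface of class VII \cite{BHPV}. A minimal class VII surface with $b_2=0$ is a Hopf or an Inoue surface \cite{Tel}. One with $b_2>0$ contains a global spherical shell \cite{OAI,VII}, and so it is diffeomorphic to $(S^1\times S^3)\sharp b_2\cpb$ \cite{Kato}.

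Hopf and Inoue surfaces have zero minimal volume (compare \cite{PP}). Indeed, a Hopf surface deforms to a quotient of $\mathbb C^2\setminus\{0\}$ by a linear group \cite{Kod}, on which the unit scalars act without fixed points. An Inoue surface is the mapping torus of an affine map of a $3$-torus or of a $3$-dimensional nilmanifold \cite{Ino}. In each case there is a polarized $F$-structure of positive rank, and \cite[Theorem 3.1]{CG86} applies.

\subsection{A collapsed block}
Let $O$ be the sphere with four holes, and $Q_m=(S^2\times O)\sharp m\cpb$. Note that $\e(Q_m)=m-4$. Let $S^1_\epsilon$ be the circle of length $\epsilon$.

\begin{prop}\label{block}
For $0<\epsilon<1$, the manifold $Q_4$ has a metric with $|\sec|\le C$, whose unit balls have volume at most $C\epsilon$, and which is isometric to $S^2\times S^1_\epsilon\times[0,1]$ near each boundary component. These product structures are compatible with the $S^2$-fibration of $\partial Q_4$.
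\end{prop}
\begin{proof}
\emph{Step 1: a closed manifold $J$.} Let $Y=\cpb\sharp\cpb$, with the $T^2$-action obtained by equivariant connected sum. It is the product of a quadrilateral with $T^2$, in which the circle generated by a vector $n_j\in\mathbb Z^2$ is collapsed over the $j$th side, $j\in\mathbb Z/4$. Each pair $(n_j,n_{j+1})$ is a basis of $\mathbb Z^2$. Define the reflection $\varrho_j$ of $T^2$ by $\varrho_jn_i=(-1)^in_i$ for $i=j,j+1$.

Take two copies of $Y$, and remove invariant balls around the four fixed points. Glue the two spheres at the vertex between sides $j$ and $j+1$ by the identity of the orbit space and by $\varrho_j$. In linear coordinates this map is $(z_1,z_2)\mapsto(z_1,\bar z_2)$, which reverses orientation. Call the resulting oriented manifold $J$.

The two truncated quadrilaterals glue to a copy of $O$. So $J$ is a flat $T^2$-bundle over $O$, in which a circle is collapsed in each fibre over $\partial O$. The monodromy $\varrho_{j-1}\varrho_j$ along the $j$th boundary circle has determinant $1$ and fixes $n_j$. Near that circle we therefore have coordinates $r\ge0$, $s\in\mathbb R$ and $(x,y)\in T^2$, with
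$$(r,s,x,y)\sim(r,s+1,x,y+nx)$$
for some fixed integer $n$, and the $y$-circle is collapsed at $r=0$. The form $\omega=dy-ns\,dx$ is well defined.

\emph{Step 2: the metric.} First remove collars of $\partial O$. Fix a metric on the remaining base, and a smooth family of flat metrics on the fibres. Arrange that near the boundary these are $dr^2+ds^2$ and $dx^2+\omega^2$. Declare the flat connection to be orthogonal to the fibres, and multiply fibre lengths by $\epsilon$. This does not change the local isometry type, so the curvature stays bounded.

Over each collar, made as long as needed, we use metrics
$$dr^2+\lambda_1(r)^2ds^2+\lambda_2(r)^2dx^2+\lambda_3(r)^2\omega_r^2,$$
where the $\log\lambda_i$ have universally bounded derivatives. Moving towards $r=0$, we make four changes in turn.
\begin{enumerate}
\item With $\omega_r=\omega$, go from $(\lambda_1,\lambda_2,\lambda_3)=(1,\epsilon,\epsilon)$ to $(1,1,\epsilon)$.
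\item Over an interval of length $1$, deform $\omega$ to $\omega'=\omega-nb(x)\,ds$. Here $b$ is a fixed periodic function with $b(x)=x$ near $0$. From now on $\omega_r=\omega'$.
\item Go from $(1,1,\epsilon)$ to $(\epsilon,\epsilon^{-1},\epsilon)$, keeping $\lambda_1\lambda_2=1$.
\item Increase $\lambda_3$ from $\epsilon$ to $1$.
\end{enumerate}
Throughout, $\lambda_3\le\lambda_1\lambda_2$, and $\lambda_2\ge1$ whenever $b$ appears. So the structure functions of the orthonormal coframe are bounded, together with their derivatives, and so is the curvature.

Finally, close the collar with a fixed function $\lambda_3$ equal to $2\pi r$ near $r=0$. This last piece is a connection metric on a disc bundle over a flat torus of area $1$. The curvature form of the connection is bounded together with its derivatives, so again $|\sec|\le C$. At each stage $\lambda_1=\epsilon$ or $\lambda_3=\epsilon$, so unit balls have volume at most $C\epsilon$.

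Near $x=0$ we have $\omega'=d(y-nsx)$, and $y-nsx$ is a well-defined angle. Hence the circle $c_j=\{r=0,\ x=0\}$ has a neighbourhood isometric to $S^1_\epsilon\times B^3$, where $B^3$ is a Euclidean ball of fixed radius. Remove a smaller tube around $c_j$, and change the metric on the rest of $B^3$, in a fixed way, so that it ends in a round cylinder.

\emph{Step 3: the complement of the circles.} Consider
$$Z=\partial(O\times D^3)=(O\times S^2)\cup(\partial O\times D^3).$$
The decomposition of $O$ in Step 1 presents $Z$ as two $4$-spheres joined by four necks, in the same pattern as the two copies of $Y$ in $J$. So there is a diffeomorphism $J\cong Z\sharp4\cpb$ which preserves the necks.

Both $c_j$ and the $j$th circle of $\partial O\times\{0\}$ cross the necks $j-1$ and $j$ once, and no other neck. The two pieces between the necks are simply connected, so these circles are homotopic. In dimension $4$, homotopic links of circles are isotopic. By uniqueness of tubular neighbourhoods, the complement of the four tubes is $Q_4$, by a diffeomorphism that preserves the $S^2$-fibres of the boundary.
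\end{proof}

\subsection{The linear bound}

\begin{theo}\label{surfaces}
Every closed complex surface satisfies $\essminvol(S)\asymp|\e(S)|$. In particular, $S$ carries an $F$-structure of positive rank if and only if $\e(S)=0$.
\end{theo}
\begin{proof}
By \eqref{song} and \eqref{lower}, we only need the upper bound in Kodaira dimension $-\infty$.

An oriented $S^2$-bundle over a surface of genus $\gamma\ge1$ admits a flat $SO(3)$-connection. For the nontrivial bundle, take the rotations by $\pi$ about two perpendicular axes as the holonomy of one handle. The resulting locally product metrics show that the minimal volume is $0$ if $\gamma=1$, and at most $4\pi^2|\e|$ if $\gamma\ge2$.

A rational surface is diffeomorphic to $S^2\times S^2$ or to $\mathbb CP^2\sharp k\cpb$, so \eqref{blow} covers it. A class VII surface, or a surface ruled over an elliptic curve, is diffeomorphic to $S_0\sharp\e(S)\cpb$ with $\minvol(S_0)=0$. So \eqref{blow} covers these too.

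It remains to treat $S\cong(S^2\times\Sigma_\gamma)\sharp k\cpb$ with $\gamma\ge2$ and $k\ge1$. Recall that the two $S^2$-bundles become diffeomorphic after one blow-up. Here $\e(S)=k-(4\gamma-4)$.

Suppose that $k\le4\gamma-4$. Cut $\Sigma_\gamma$ into $\gamma-1$ copies of $O$, and place at most four of the blown-up points over each. This cuts $S$ into blocks $Q_m$ with $0\le m\le4$, of which at most $|\e(S)|$ have $m<4$.

On each block $Q_4$, use Proposition \ref{block}. On $Q_0,\dots,Q_3$, fix metrics which are products near the boundary $S^2\times S^1_1$. Add collars along which the circle shrinks exponentially to length $\epsilon$. These blocks then have curvature and volume bounded independently of $\epsilon$. Glue the blocks by fibre-preserving isometries which match the orientations of the base and of the fibre. The result is an oriented $S^2$-bundle over $\Sigma_\gamma$ blown up $k$ times, so it is $S$.

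After a universal rescaling we have $|\sec|\le1$. On the blocks $Q_4$ the injectivity radius is at most $C\epsilon^{1/4}$. So for every $\delta>0$, the set $\{\injrad>\delta\}$ has volume at most $C|\e(S)|$ once $\epsilon$ is small. Hence $\essminvol(S)\le C|\e(S)|$. In particular it vanishes for $k=4\gamma-4$, and \eqref{blow} then gives the bound for $k>4\gamma-4$.

If $\e(S)=0$, then $\essminvol(S)=0$. So $S$ has metrics with $|\sec|\le1$ whose injectivity radius is arbitrarily small everywhere, and \cite{CG90} provides an $F$-structure of positive rank. Conversely, such a structure forces $\e(S)=0$ \cite{CG86}.
\end{proof}

One cannot replace $\essminvol$ by $\minvol$ in Theorem \ref{surfaces}. The surface $(S^2\times\Sigma_\gamma)\sharp(4\gamma-4)\cpb$ has $\e=0$ and signature $4-4\gamma$, so its minimal volume is at least $c(\gamma-1)$ by the Chern--Weil formula.

\end{document}
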